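# Stability of exact mobility edges in nonseparable high-dimensional quasiperiodic networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Starting from the exact mobility edges of separable quasiperiodic networks [J.-H. Zhang, S.-Z. Li, and Z. Li, arXiv:2611.19152], we prove that their phase diagram survives when the conditions for solvability are weakly broken. In any dimension, we add an arbitrary finite-range quasiperiodic perturbation of size $\varepsilon$ with finitely many harmonics. It may contain nonseparable potentials and couplings between links of different directions. We exclude windows of width $(\ln 1/\varepsilon)^{-c}$ around finitely many explicit energies, and a set of frequencies of comparably small measure. At all other energies, the self-duality criterion still decides whether a wave packet escapes along each axis. The spectrum is pure point with exponentially decaying eigenfunctions where no axis is extended, and purely absolutely continuous where at least one is. No large or small potential is required. We also obtain, in every dimension $n\ge2$, open families of nonseparable networks in which localized and extended spectra coexist.

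## I. INTRODUCTION

Interference in a disordered medium can trap a particle at some energies and let it propagate at others. The energies separating these behaviors are called mobility edges [1,2].

Quasiperiodic lattices allow such transitions to be located exactly. Self-duality predicts the transition of the Aubry-André (AA) chain [3], and the prediction has been proved [4,5]. Several related chains have exact mobility edges [6–8]. In one-dimensional networks, they come from a self-duality that appears only after the periodic sites are eliminated [9].

In higher dimensions, exact edges were found for a decorated Lieb lattice [10]. Zhang, Li, and Li [11] derived the criterion $g(E)V=\pm2t^\kappa$ for general bond-decorated networks. Wu *et al.* [12] obtained direction-resolved edges in two dimensions and observed the corresponding phases in waveguide arrays. These derivations require a separable potential and links that do not couple to each other, so that the reduced problem is a sum of independent chains.

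Once the directions are coupled, duality alone no longer determines the phases. Nonseparable self-dual models can have an intermediate diffusive phase [13], or partially extended states at arbitrarily strong potential [14]. Rigorous results for bounded analytic nonseparable potentials give localization when the potential is sufficiently large [15–17] and, by duality, absolutely continuous spectrum when it is sufficiently small (see [18] and the discussion in [17]). They do not apply near a mobility edge, where hopping and potential are comparable. To our knowledge, it has remained open whether the phase diagrams of [10–12] survive even an arbitrarily weak coupling between directions.

In this work we prove that they do, up to a window around each edge that closes with the perturbation. We follow Bourgain's multiscale scheme [16,17], but start it from the separable network instead of the limit of zero hopping. The starting estimate is obtained from the time evolution of the constituent chains, and it holds arbitrarily close to self-duality. A partial duality and a nondegeneracy result for dispersion relations then give the extended and partially extended phases. All results are analytical.

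## II. Hidden Self-Duality and Nonseparable Couplings

Each cell $r\in\mathbb Z^n$ contains a primary site and $n$ links, with $m$ sites in total. The link in direction $\mu$ has a finite Hermitian Hamiltonian $h_\mu$ and couples to its two endpoints through vectors $a_\mu,b_\mu$. Links may be empty, and we allow a direct hopping $t_\mu$. For frequencies and phases $\alpha,\theta\in\mathbb T^n$, let

$$(U_\mu\psi)(r)=\psi(r+e_\mu),\qquad (W_\mu\psi)(r)=e^{2\pi i(\theta_\mu+r_\mu\alpha_\mu)}\psi(r).$$

Write $\psi=(\psi_0,\psi_1,\dots,\psi_n)$ for the primary and link amplitudes. With $\Gamma_\mu=a_\mu+b_\mu U_\mu$ and $V_\mu>0$, the separable network is

$$
\begin{aligned}
(H_0\psi)_0&=\sum_\mu\Big(\tfrac{V_\mu}2W_\mu+t_\mu U_\mu+\mathrm{h.c.}\Big)\psi_0+\sum_\mu\Gamma_\mu^\dagger\psi_\mu,\\
(H_0\psi)_\mu&=\Gamma_\mu\psi_0+h_\mu\psi_\mu .
\end{aligned}\tag{1}
$$

Put $G_\mu=(E-h_\mu)^{-1}$. The equation $(H_0-E)\psi=f$ is equivalent to

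$$\psi_\mu=G_\mu(\Gamma_\mu\psi_0-f_\mu),\qquad F(E)\psi_0=f_0+\sum_\mu\Gamma_\mu^\dagger G_\mu f_\mu,\tag{2}$$

where

$$F(E)=\sum_\mu\Big(w_\mu(E)U_\mu+\tfrac{V_\mu}2W_\mu+\mathrm{h.c.}\Big)-z(E),\qquad w_\mu(E)=t_\mu+a_\mu^\dagger G_\mu b_\mu ,$$

and $z(E)=E-\sum_\mu(a_\mu^\dagger G_\mu a_\mu+b_\mu^\dagger G_\mu b_\mu)$. This is the reduction of [9,11,12]. In the notation of [11], $g=t^\kappa/w_\mu$, and the self-duality condition reads $2|w_\mu(E)|=V_\mu$.

We assume that no $2|w_\mu|$ is identically equal to $V_\mu$, which is automatic if $t_\mu=0$. The self-dual energies and the link eigenvalues then form a finite set

$$\mathcal Z=\bigcup_\mu\Big(\{E:2|w_\mu(E)|=V_\mu\}\cup\operatorname{spec}h_\mu\Big).$$

On each interval disjoint from $\mathcal Z$, the set of directions

$$X=\{\mu:\ 2|w_\mu(E)|>V_\mu\}\tag{3}$$

is constant.

We now break separability. Let $|\cdot|$ be the maximum norm on $\mathbb Z^n$, fix any integer $R\ge1$, and set

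$$H=H_0+P,\qquad P=\sum_{|p|,|q|\le R}\big(C_{pq}W^qU^p+\mathrm{h.c.}\big),\qquad \sum_{p,q}\|C_{pq}\|\le\varepsilon .\tag{4}$$

Here $p,q\in\mathbb Z^n$ are multi-indices and the $C_{pq}$ are arbitrary $m\times m$ matrices. This class includes products of cosines in different directions, potentials on the links, diagonal or modulated hopping, and couplings between perpendicular links.

**Theorem.** *Fix the network parameters in (1) and the range $R$. There are $c_0,\varepsilon_0>0$ with the following property. Let $0<\varepsilon<\varepsilon_0$ and*

$$\Delta=(\ln 1/\varepsilon)^{-c_0}.$$

*For every choice of the $C_{pq}$ in (4), there is a set $\Omega\subset\mathbb T^n$ of measure at least $1-\Delta$ such that the following holds for $\alpha\in\Omega$ and almost every $\theta$. Let $I$ be any open interval at distance at least $\Delta$ from $\mathcal Z$, and let $X$ be given by (3).*

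1. *If $X=\emptyset$, then $H$ has pure point spectrum in $I$, with exponentially decaying eigenfunctions.*
2. *If $X\ne\emptyset$, then $H$ has purely absolutely continuous spectrum in $I$.*
3. *Every $\psi\in\operatorname{Ran}\mathbf 1_I(H)$ escapes along the directions in $X$ and is confined along the others:*

$$\lim_{t\to\infty}\|\mathbf 1_{|r_\mu|\le L}\,e^{-itH}\psi\|=0\quad\text{for every }L\qquad(\mu\in X),$$

$$\lim_{L\to\infty}\sup_t\|\mathbf 1_{|r_\mu|>L}\,e^{-itH}\psi\|=0\qquad(\mu\notin X).$$

Thus every mobility edge of the nonseparable network lies within $\Delta$ of $\mathcal Z$.

For $P=0$, let $\varepsilon\to0$ along a sequence for which the $\Delta$ are summable. By the Borel-Cantelli lemma, the conclusions then hold on every component of $\mathbb R\setminus\mathcal Z$, for almost every $(\alpha,\theta)$. This special case is the phase diagram of [10–12].

For $P\neq0$ the edges do move. For example, $P=\varepsilon(W_1+W_1^\dagger)$ changes $V_1$ by $2\varepsilon$ and shifts the self-dual energies of the first direction only.

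## III. Robust Mobility Edges in Representative Networks

Table I lists $\mathcal Z$ for the undecorated lattice and for the networks of [11]. Zeros of $w_\mu$ need no special treatment.

**TABLE I.** Effective hopping and excluded energies for uniform hopping strength $t$. The link entries follow from the functions $g(E)$ in [11]. In model II the onsite parameters equal $t$, and $d(E)=E^4-6t^2E^2+t^4$.

| Network | $w_\mu(E)$, up to sign | $\mathcal Z$ |
|---|---|---|
| Undecorated, $V_\mu\ne2t$ | $t$ | empty |
| Lieb | $t^2/E$ | $0$ and $\pm2t^2/V_\mu$ |
| Model I | $t^3/(E^2-t^2)$ | $\pm t$ and real roots of $E^2=t^2\pm2t^3/V_\mu$ |
| Model II | $2t^4E/d(E)$ | real roots of $d(E)=0$ and $V_\mu d(E)=\pm4t^4E$ |
| Model III | $t^2(3E-4t)/(E^2-2t^2)$ | $0,\pm\sqrt2t$ and real roots of $V_\mu(E^2-2t^2)=\pm2t^2(3E-4t)$ |

In the first row the theorem covers the entire spectrum. Localization of the $n$-dimensional AA model is therefore stable for every $V>2t$, and its absolutely continuous spectrum is stable for every $V<2t$.

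We next show that different phases really occur in a single nonseparable operator. Take one site of energy $5n$ per link, with $a_\mu=b_\mu=1$ and $t_\mu=0$. Choose any set of directions $X_0$. Put $V_\mu=1/(7n)$ for $\mu\in X_0$ and $V_\mu=1$ otherwise. Since $w_\mu=1/(E-5n)$, the self-dual energies lie at distances $14n$ and $2$ from $5n$, respectively.

The potential has norm at most $n$, and the coupling to the links has norm at most $2\sqrt n$. The ends of the spectrum are therefore bounded from outside by eigenvalues of

$$\begin{pmatrix}v&2\sqrt n\\2\sqrt n&5n\end{pmatrix}$$

with $v=\pm n$. For irrational $\alpha_\mu$, trial states that are constant on large cubes give bounds from inside, with $v=0$. Hence

$$5n+\tfrac23\le\max\operatorname{spec}H_0\le5n+1,\qquad -n-1\le\min\operatorname{spec}H_0\le0 .$$

Both ends are at distance at least $2/3$ from $\mathcal Z$, and $P$ moves them by at most $2\varepsilon$. So the top of the spectrum of $H$ is extended in all directions, while the bottom is extended exactly along $X_0$. For $X_0=\emptyset$, Anderson localization and absolutely continuous spectrum coexist for every sufficiently small perturbation (4), at the frequencies and phases given by the theorem.

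## IV. From Separable Chains to Coupled Networks

We now prove the theorem from four propositions, which are proved in the appendices. The constants $C,c>0$ may change from line to line.

It suffices to treat the components $I$ of $\{E:\operatorname{dist}(E,\mathcal Z)>\Delta\}$ inside a fixed bounded open interval containing the spectrum. Their number is bounded. Each $4|w_\mu|^2-V_\mu^2$ is a nonzero rational function of real $E$ whose real zeros and poles lie in $\mathcal Z$. Hence there is $C_0\ge2$ such that, with $\delta=\Delta^{C_0}$ and $\Delta$ small,

$$\|G_\mu\|\le\delta^{-1},\qquad \frac{\min(2|w_\mu|,V_\mu)}{\max(2|w_\mu|,V_\mu)}\le1-\delta\qquad(E\in I).$$

### A. Partial duality

Define $\tilde H=\tilde H_0+\tilde P$ by the substitution

$$U_\mu\to W_\mu,\qquad W_\mu\to U_\mu^\dagger\qquad(\mu\in X),\tag{5}$$

which preserves $U_\mu W_\mu=e^{2\pi i\alpha_\mu}W_\mu U_\mu$. We denote the phase of $\tilde H$ by $x$. This operator is self-adjoint and has range at most $R$. A translation by $y$ replaces $x$ by $x+y\alpha$, where $y\alpha=(y_1\alpha_1,\dots,y_n\alpha_n)$.

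The reduction (2) applies to $\tilde H_0$ and gives

$$\tilde F=\sum_\mu\lambda_\mu J_\mu-z(E),\qquad c\le\lambda_\mu=\max(|w_\mu|,V_\mu/2)\le C/\delta.\tag{6}$$

Here $J_\mu$ acts on the coordinate $r_\mu$. Up to a shift of its phase, it is a chain

$$J=\tau U+\bar\tau U^\dagger+2\cos2\pi(x+r\alpha),\qquad|\tau|\le1-\delta .\tag{7}$$

Thus every direction of $\tilde H_0$ is on the localized side of its transition.

### B. Estimates at all scales

Let $Q_N(y)$ be the cube of radius $N$ about $y$, and $Q_N=Q_N(0)$. Write $\|\cdot\|_Q$ for the $\ell^2$ norm on $Q$. Given a rate $\gamma_N\in(0,1]$, let $\beta_N(x,E)$ be the smallest nonnegative number such that, for all $\psi$,

$$|\psi(0)|^2\le\beta_N^2\Big(e^{2N}\|(\tilde H-E)\psi\|^2_{Q_{N-R}}+e^{-2\gamma_NN}\|\psi\|^2_{Q_N}\Big).\tag{8}$$

Only the values of $\psi$ on $Q_N$ enter, and no boundary condition is imposed. We call a subset of $\mathbb T^n$ *$\eta$-thin* if it meets every coordinate line in measure at most $\eta$. We write $\|\cdot\|_{\mathbb T}$ for the distance to the integers.

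**Proposition 1.** *Let $\delta$ be small, and suppose that $\|j\alpha_\mu\|_{\mathbb T}\ge\delta/j^2$ for all $j\ge1$ and all $\mu$. Let $\delta^{-60}\le N\le\ln(1/\varepsilon)$ and $\gamma_N=N^{-11/12}$. Then $\{x:\beta_N(x,E)>1\}$ is $e^{-N^{1/12}}$-thin for every $E\in I$.*

Appendix B fixes $\sigma=\sigma(n)\le1/12$, with $1/\sigma$ a power of two. For a large integer $N_0$ we use the scales $\mathcal N=\{N_0^{2^j}:j\ge0\}$. Write $N^+=N^{2/\sigma^2}$ and define

$$\gamma_N=N^{-11/12}\quad(N<N_0^+),\qquad\gamma_{N^+}=\gamma_N(1-2N^{-1/20}).$$

Then $\gamma_N\ge N^{-11/12}$ on $\mathcal N$, and $\gamma:=\frac12\inf_{\mathcal N}\gamma_N>0$. Consider the following property of $\alpha$:

$$\{x:\beta_N(x,E)>1\}\text{ is }e^{-N^\sigma}\text{-thin for every }E\in I.\tag{$\mathrm P_N$}$$

**Proposition 2.** *Outside a set of $\alpha$ of measure at most $1/N_0$, if $(\mathrm P_N)$ holds for the scales $N\in\mathcal N$ below $N_0^+$, then it holds for all $N\in\mathcal N$.*

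The required lower bound on $N_0$ depends only on the network parameters and $R$. Call $\alpha$ *admissible* if it avoids this exceptional set and satisfies all the $(\mathrm P_N)$.

**Proposition 3.** *For almost every admissible $\alpha$ and almost every $x$, the spectrum of $\tilde H(x)$ in $I$ is pure point, and its eigenfunctions are $O(e^{-\gamma|r|})$.*

**Proposition 4.** *Let $\alpha$ be admissible and let $\mathcal K$ be a measurable subset of a coordinate line in $\mathbb T^n$. Let $(E(x),u(x))$, $x\in\mathcal K$, be measurable normalized eigenpairs of $\tilde H(x)$, with $E(x)\in I$ and $|u(x;r)|\le Ce^{-\gamma|r|}$ for some $C$. Then the preimage under $E$ of every null set is null.*

### C. Proof of the theorem

Take $N_0=\lceil\delta^{-60}\rceil$ and $c_0=\sigma^2/(122\,C_0)$. Then $N_0^+\le\ln(1/\varepsilon)$ for small $\varepsilon$. The Diophantine condition of Proposition 1 fails on a set of measure at most $4n\delta$. So Propositions 1–4 apply on all the intervals $I$, outside a set of $\alpha$ of measure at most $4n\delta+C/N_0\le\Delta$. Fix such an $\alpha$.

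Let $Y$ be the complement of $X$, and write $x=(k,\theta_Y)$ with $k\in\mathbb T^X$. We apply the duality transformation of [19] in the directions $X$:

$$(\mathcal D\Phi)(\theta;r)=\sum_{j\in\mathbb Z^X}e^{2\pi ij\cdot(\theta_X+r_X\alpha_X)}\int e^{2\pi ik\cdot r_X}\,\Phi(k,\theta_Y;j,r_Y)\,dk .\tag{9}$$

This map is unitary on $L^2(\mathbb T^n;\ell^2)$ and implements (5), so $H\mathcal D=\mathcal D\tilde H$.

The eigenpairs of a measurable family of self-adjoint operators can be enumerated measurably [20]. By Proposition 3, after subdividing the domains, we obtain countably many branches $(E(x),u(x))$, each satisfying a uniform bound $|u(x;r)|\le Ce^{-\gamma|r|}$. Together they span $\operatorname{Ran}\mathbf 1_I(\tilde H(x))$ for almost every $x$.

For a bounded function $\phi$ on the domain of a branch, set $\Psi_\theta[\phi]=\mathcal D(\phi u)(\theta;\cdot)$. Countably many of the vectors $\mathcal D(\phi u)$ span a dense subspace of $\int^\oplus\operatorname{Ran}\mathbf 1_I(H(\theta))\,d\theta$. Their values therefore span a dense subspace of almost every fiber. Statements 2 and 3 are preserved under closed linear spans, so it suffices to check them on these vectors. Statement 1 is Proposition 3 itself.

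Plancherel's theorem in $k$ and the triangle inequality in $j$ give, for each fixed $\theta$,

$$\big\|e^{\gamma|r_Y|/3}\Psi_\theta[\phi]\big\|\le C\|\phi(\cdot,\theta_Y)\|_{L^2(dk)}.\tag{10}$$

The sum (9) converges absolutely, so $H\Psi_\theta[\phi]=\Psi_\theta[E\phi]$. Polynomial approximation and (10) extend this to $f(H)\Psi_\theta[\phi]=\Psi_\theta[f(E)\phi]$ for continuous $f$. Taking $f(E)=e^{-itE}$ in (10) proves confinement along $Y$.

Taking general $f$ shows that the spectral measure of $\Psi_\theta[\phi]$ is at most a constant times the image of $|\phi|^2dk$ under $E$. If $X\neq\emptyset$, that image is absolutely continuous by Proposition 4 and Fubini's theorem. This proves statement 2.

Finally, let $\mu\in X$ and write $k=(k_\mu,k')$. The norm of $e^{-itH}\Psi_\theta[\phi]$ on a hyperplane of fixed $r_\mu$ is at most

$$\sum_{j,r_Y}\Big(\int dk'\,\Big|\int e^{-itE}e^{2\pi ik_\mu r_\mu}\,\phi\,u(x;j,r_Y)\,dk_\mu\Big|^2\Big)^{1/2}.$$

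By Proposition 4, the inner integral is the Fourier transform of an absolutely continuous measure, so it tends to zero as $t\to\infty$. The exponential bound on $u$ allows dominated convergence. This proves escape along $X$. ∎

## V. Conclusion

The phase diagram given by hidden self-duality persists under weak nonseparable potentials and cross-dimensional couplings, in every dimension. Its localized, extended, and partially extended phases keep their spectral type and their directions of transport. Any change is confined to shrinking windows around the self-dual energies and the link eigenvalues.

We make no claim inside these windows, and we do not expect their logarithmic width to be optimal. As in [16,17], the frequency set depends on the Hamiltonian and is controlled only in measure. Extending the result to a prescribed frequency vector, and deciding whether new phases appear inside the windows, are natural next questions.

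## Appendix A: Derivation of the initial estimate

### 1. A single chain

Part (a) below adapts Jitomirskaya's interpolation argument [4], and part (c) uses the contour method of [21]. We need the bounds to be uniform as $|\tau|\to1$.

**Lemma 1.** *Let $J$ be given by (7), with $\delta$ small and $\|j\alpha\|_{\mathbb T}\ge\delta/j^2$ for $j\ge1$. Let $\ell\ge\delta^{-10}$ be an integer and $s=e^{-\sqrt\ell}$.*

*(a) For each $z\in[-5,5]$ there is a union $\Theta_z$ of at most $12\ell$ arcs of length $2s$ such that, for $x\notin\Theta_z$ and all $\varphi$,*

$$|\varphi(0)|\le e^{3\ell}\max_{|r|\le\ell}|((J-z)\varphi)(r)|+s\max_{|r|\le\ell}|\varphi(r)|.$$

*(b) For every real $z$, the spectral measure $\nu_x$ of $|0\rangle$ satisfies*

$$\int\nu_x([z-e^{-4\ell},z+e^{-4\ell}])\,dx\le25\ell s .$$

*(c) For every $x$ and $|t|\le e^{6\ell}$, we have $\|\mathbf 1_{|r|>\ell^4}e^{-itJ}|0\rangle\|\le Ce^{-6\ell}$.*

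*Proof.* (a) Let $d_k(x)$ be the determinant of $J-z$ on $[0,k-1]$, and let $p_k=\max_x|d_k|$. This is a trigonometric polynomial of degree $k$ whose top coefficient has modulus one. Hence $1\le p_k\le9^k$.

There is $k\in[\delta\ell/50,\ell]$ such that

$$p_i\le e^{\delta k/20}p_k\qquad(i\le k).\tag{A1}$$

Indeed, if $\max_{i\le\ell}p_i\le e^{\delta\ell/20}$, take $k=\ell$. Otherwise take an index attaining the maximum.

Call $x$ *regular* if $|d_k(x-j\alpha)|\ge e^{-\delta k/10}p_k$ for some integer $j\in[k/4,3k/4]$. For such $x$, express $\varphi(0)$ through the Green function of the interval $[-j,k-1-j]$. By Cramer's rule and (A1), the coefficients of the two exterior boundary values are each at most

$$|\tau|^{k/4}e^{3\delta k/20}\le e^{-\delta k/10}\le s/2 .$$

The coefficients of $(J-z)\varphi$ have total modulus at most $k9^ke^{\delta k/10}\le e^{3\ell}$. It remains to cover the irregular phases.

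For $|\zeta|=1$, let $\Pi_x(\zeta)$ be the product of $|\zeta-e^{2\pi i(x-j\alpha)}|$ over the integers $j\in[k/4,3k/4]$, with the smallest factor omitted. We claim that

$$|\ln\Pi_x(\zeta)|\le\omega:=C\delta^{-1/2}k^{3/4}\ln k .\tag{A2}$$

At most one factor is below $\delta/k^2$. Up to $O(\ln k)$, the logarithm is therefore an orbit sum of $f(y)=\ln\max(|1-e^{2\pi iy}|,\delta/k^2)$. This function has mean $O(k^{-2})$, and its variation and maximum modulus are $O(\ln k)$. Let $q$ be the largest continued-fraction denominator of $\alpha$ not exceeding $\sqrt k$. The Diophantine condition gives $q\ge\delta^{1/2}k^{1/4}$. By the Denjoy-Koksma inequality, a sum over $q$ consecutive points differs from $q\int f$ by at most $\operatorname{Var}f$. Splitting the orbit into such blocks and a remainder proves (A2).

Suppose that $x_1,\dots,x_5$ are irregular, with $\|x_a-x_b-j\alpha\|_{\mathbb T}\ge s$ for all $a\ne b$ and $|j|\le k$. The nodes $e^{2\pi i(x_a-j\alpha)}$, $j\in[k/4,3k/4]$, are distinct, and there are at least $2k+1$ of them. By (A2), each Lagrange basis polynomial for these nodes has modulus at most $16s^{-4}e^{10\omega}$ on the unit circle. Now $\zeta^kd_k$ is a polynomial of degree $2k$ in $\zeta=e^{2\pi ix}$, so interpolation gives

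$$p_k\le80k\,e^{4\sqrt\ell+10\omega-\delta k/10}\,p_k .$$

Since $\ell\ge\delta^{-10}$ and $k\ge\delta\ell/50$, the prefactor is below one for small $\delta$. This is a contradiction.

A maximal separated family of irregular phases thus has at most four members. Every irregular phase lies within $s$ of one of at most $4(2k+1)\le12\ell$ points.

(b) Since $\|J\|\le4$, we may assume $|z|\le5$. Let $\varphi$ be the spectral projection of $|0\rangle$ onto the given interval. For $x\notin\Theta_z$, part (a) gives $\|\varphi\|^2=\varphi(0)\le2s\|\varphi\|$. The integral is therefore at most $24\ell s+4s^2$.

(c) Let $z\in[-5,5]$ and $\varphi=(J-z\mp ie^{-6\ell})^{-1}|0\rangle$, so that $\|\varphi\|\le e^{6\ell}$. The points $x+r\alpha$ with $\ell<r\le\ell^4$ are separated by more than $2s$. At most $12\ell$ of them lie in $\Theta_z$, so some run of at least $\ell^3/13$ consecutive sites avoids $\Theta_z$.

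On this run, (a) gives $|\varphi(r)|\le e^{-1}\max_{|r'-r|\le\ell}|\varphi(r')|$. By iteration, $|\varphi|\le e^{6\ell-\ell^2/30}$ at two central sites $r_0,r_0+1$. Applying $J-z\mp ie^{-6\ell}$ to $\mathbf 1_{r>r_0}\varphi$ leaves only terms from these two sites. Hence

$$\|\mathbf 1_{r>\ell^4}\varphi\|\le2e^{12\ell-\ell^2/30},$$

and the same holds on the left. Now write $e^{-itJ}$ as a Cauchy integral over the rectangle with corners $\pm5\pm ie^{-6\ell}$. The exponential factor is at most $e$ on this contour. The last estimate controls the horizontal sides, and the vertical sides contribute $O(e^{-6\ell})$. ∎

### 2. Proof of Proposition 1

Set $\ell=\lfloor N^{1/5}\rfloor$ and $T=e^{5\ell}$, and define

$$v=\frac1T\int_0^Te^{-it\tilde F}|0\rangle\,dt,\qquad g=\frac iT\int_0^T(T-t)e^{-it\tilde F}|0\rangle\,dt .$$

Then $\|g\|\le T$, and integration by parts gives $\tilde Fg=|0\rangle-v$. By (6), the vector $e^{-it\tilde F}|0\rangle$ is, up to a phase, a tensor product of evolutions in single chains. Since $\lambda_\mu T\le e^{6\ell}$, Lemma 1(c) shows that $g'=\mathbf 1_{Q_{\ell^4}}g$ satisfies $\|g-g'\|\le Ce^{-\ell}$ for every $x$.

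In terms of the spectral measures of the $n$ chains,

$$\|v\|^2\le\int\min\Big(1,\frac{4}{T^2\big(\sum_\mu\lambda_\mu\epsilon_\mu-z(E)\big)^2}\Big)\prod_\mu d\nu^{(\mu)}_{x_\mu}(\epsilon_\mu).$$

Choose any direction $\mu$, and fix the phases and spectral variables of all the others. By Lemma 1(b), the average over $x_\mu$ is at most $25\ell s+Ce^{-2\ell}\le26\ell s$. By Markov's inequality, $\|v\|\le s^{1/4}$ outside a $26\ell s^{1/2}$-thin set.

For the remaining $x$, use $\|\tilde F\|\le C/\delta$ and pair $|0\rangle=\tilde Fg'+(|0\rangle-\tilde Fg')$ with any $\varphi$. This gives

$$|\varphi(0)|\le e^{5\ell}\|\tilde F\varphi\|_{Q_{\ell^4}}+2s^{1/4}\|\varphi\|_{Q_{\ell^4+1}}.$$

Require this inequality at the $n+1$ sites $0,e_1,\dots,e_n$, and apply it to $\varphi=\psi_0$. Equation (2) and $\|\tilde P\|\le2\varepsilon$ yield

$$|\psi(0)|\le C\delta^{-2}e^{5\ell}\|(\tilde H-E)\psi\|_{Q_{N-R}}+C\delta^{-2}\big(s^{1/4}+\varepsilon e^{5\ell}\big)\|\psi\|_{Q_N}.$$

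Here $\delta^{-1}\le N$, $\varepsilon\le e^{-N}$, and $\sqrt\ell\sim N^{1/10}$. Hence $\beta_N\le1$ outside an $e^{-N^{1/12}}$-thin set. ∎

## Appendix B: Multiscale analysis

### 1. Elimination of frequencies

A semialgebraic set has degree at most $B$ if it is a Boolean combination of $s$ polynomial inequalities of degree at most $d$, with $sd\le B$. In a bounded number of variables, eliminating a bounded number of quantifiers gives degree at most $B^C$, and the number of connected components is at most $B^C$ [22, Chap. 9].

We use Lemmas 1.18 and 1.20 of [16], which are restated in Sec. 2 of [17]. Their constants depend only on the dimensions.

**(S1)** Let $S\subset[0,1]^d\times[0,1]^r$ have degree at most $B$, and suppose that $\operatorname{mes}\{y:(y,t)\in S\}<\eta$ for every $t$. Then the tuples $(y_1,\dots,y_{2^r})$ for which some $t$ satisfies $(y_i,t)\in S$ for all $i$ form a set of degree at most $B^C$ and measure at most $B^C\eta^c$.

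**(S2)** Let $S\subset[0,1]^{d(p+1)}$ have degree at most $B$ and measure below $\eta$. Let $\mathcal M_1,\dots,\mathcal M_p\subset\mathbb Z^d$ be finite. Let $m_i^-$ and $m_i^+$ be the smallest and largest moduli of coordinates occurring in $\mathcal M_i$. Suppose that $m_{i+1}^->(Bm_i^+)^C$ and $(m_p^+)^C<1/\eta$. Then

$$\operatorname{mes}\{\alpha:(\alpha,k^1\alpha,\dots,k^p\alpha)\bmod1\in S\text{ for some }k^i\in\mathcal M_i\}\le B^C/m_1^- .$$

Closedness of $S$ is not needed, since $S$ is an increasing union of closed semialgebraic sets of comparable degree. The next lemma is a form of Bourgain's annulus argument.

**Lemma 2.** *There is $L=L(n)$ such that the following holds for every sufficiently large $D$, depending on $n$. Let $B$ be large, $\ln(1/\eta)\ge(\ln B)^2$, and $K_j=B^{D^j}$.*

*(a) Let $S$ be a set of triples $(\alpha,x,E)$ of degree at most $B$, with all sections $S(\alpha,E)$ $\eta$-thin. Outside a set of $\alpha$ of measure $1/B$, every $(x,E)$ has an index $1\le j\le L$ such that $x+k\alpha\notin S(\alpha,E)$ for all $K_j\le|k|<K_{j+1}$.*

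*(b) Let $S$ be a set of pairs $(\alpha,y)$ of degree at most $B$, with all sections $S(\alpha)$ $\eta$-thin. Outside a set of $\alpha$ of measure $1/B$, we have $k\alpha\notin S(\alpha)$ for all $K_{n+1}\le|k|<K_{n+2}$.*

*Proof.* Give an integer *level* $j\ge1$ if its modulus lies in $[K_j,K_{j+1})$, and level $0$ if its modulus is below $K_1$.

(a) If the conclusion fails at $(\alpha,x,E)$, then for each $j\le L$ there is a vector $k$ of top level $j$ with $x+k\alpha\in S(\alpha,E)$. Let $p=2^{2n+1}$. For $L$ large we can select $k^1,\dots,k^p$ among these vectors, a nonempty set $Z$ of coordinates, and a level $j_0$, such that:

- all coordinates outside $Z$ have level at most $j_0$;
- the $Z$-coordinates of $k^1$ have level at least $j_0+2$;
- the levels of the $Z$-coordinates of $k^{i+1}$ exceed all levels of $k^i$ by at least two.

Indeed, an infinite sequence of level vectors with top levels $1,2,\dots$ has a subsequence along which each coordinate is constant or diverges, and at least one diverges. Such a subsequence contains the stated pattern. There are finitely many level vectors of each top level, so König's lemma gives a finite $L(n)$.

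Fix $Z$, $j_0$, and the levels. The number of choices depends only on $n$. Put $K=K_{j_0+1}$. Consider the pairs $(y,t)$, with $y\in[0,1]^Z$ and $t=(\alpha,x,E)$, such that

$$x+(y,k'\alpha_{Z^c})\in S(\alpha,E)\quad\text{for some }k'\in\mathbb Z^{Z^c},\ |k'|<K.$$

This set has degree at most $K^C$, and its sections at fixed $t$ have measure at most $K^C\eta$. By (S1), the tuple $(k^1_Z\alpha_Z,\dots,k^p_Z\alpha_Z)$ lies in a set independent of $t$, of degree at most $K^C$ and measure at most $K^C\eta^c$.

Apply (S2) to the product of $[0,1]^Z$ with this set. Take $\mathcal M_i$ to be the vectors with the prescribed levels. For large $D$ the hypotheses hold, and the exceptional measure is at most $K^{C-D}\le B^{-2}$. Summing over the choices proves (a).

(b) The top level of $k$ is $n+1$, so some level $j_0+1\in\{1,\dots,n\}$ is unoccupied. Let $Z$ be the coordinates above that level, and put $K=K_{j_0+1}$. Fix $\alpha_{Z^c}$. The pairs $(\alpha_Z,y)$ such that $(y,k'\alpha_{Z^c})\in S(\alpha)$ for some $|k'|<K$ form a set of degree at most $K^C$ and measure at most $K^C\eta$. Now (S2) with $p=1$ gives the bound $K^{C-D}$. Integrate over $\alpha_{Z^c}$ and sum over $Z$ and $j_0$. ∎

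We now build the set to which Lemma 2(a) is applied. Taylor expansion to degree $N^2$ in $(\alpha,x)$ gives a Hermitian polynomial matrix $\hat H_N$ within $e^{-4N}$ of the restriction of $\tilde H$ to $Q_N$. Changing $\tilde H-E$ in (8) by at most $e^{-3N}$ changes $\beta_N$ by a factor $1+O(e^{-N})$.

Define $\hat\beta_N$ by using $\hat H_N$ in (8). The condition $\hat\beta_N\le3/2$ says that a Hermitian matrix of size $m(2N+1)^n$ is positive semidefinite. It is therefore decided by the signs of the coefficients of the characteristic polynomial.

Start from the set $\{\hat\beta_N>3/2\}$. Discard all $(\alpha,E)$ whose section contains a coordinate segment of length $2e^{-N^\sigma}$, and call the result $S_N$. For large $N$, it has degree at most $N^{C(n)}$, and all its sections are $N^{C(n)}e^{-N^\sigma}$-thin. If $\alpha$ satisfies $(\mathrm P_N)$, nothing is discarded at that $\alpha$, and

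$$x\notin S_N(\alpha,E)\ \Longrightarrow\ \beta_N(x,E)\le2 .$$

Fix a large power of two $D\ge n+5$, and set

$$\sigma=D^{-L-2},\qquad B=N^{2/\sigma},\qquad\text{so that }N^+=K_{L+2}.$$

For large $D$ we have $\deg S_N\le B$. Apply Lemma 2(a) to $S_N$ for every $N\in\mathcal N$. The union of the exceptional sets has measure at most $1/N_0$. This is the set excluded in Proposition 2. For every other $\alpha$ satisfying $(\mathrm P_N)$, each $(x,E)$ has some $K\in\{K_1,\dots,K_L\}$ with

$$\beta_N(x+k\alpha,E)\le2\qquad(K\le|k|<K^D).\tag{B1}$$

### 2. Propagation and absence of resonances

**Lemma 3.** *Let $u\ge0$ be a function on a finite set $\Lambda$, and let $\Lambda'\subset\Lambda$. Suppose that every $y\in\Lambda'$ has a cube $Q_{M_y}(y)\subset\Lambda$ with*

$$u(y)\le b+\tfrac12e^{-\bar\gamma M_y}\max_{Q_{M_y}(y)}u,$$

*where $b,\bar\gamma\ge0$. Then $u(r)\le2b+\max_{y\in\Lambda\setminus\Lambda'}e^{-\bar\gamma|r-y|}u(y)$ for all $r\in\Lambda$.*

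*Proof.* Let $u_*$ be the maximum of $e^{-\bar\gamma|r-y|}u(y)$ over $y\in\Lambda$, so that $u(r)\le u_*$. If it is attained outside $\Lambda'$, we are done. Otherwise $u_*\le b+u_*/2$. ∎

Put $\gamma'=\gamma_N(1-N^{-1/20})\ge1/N$ and $f=(\tilde H-E)\psi$. Since $\gamma_NN\ge N^{1/12}$, the bound $\beta_N(x+y\alpha,E)\le3$ implies

$$|\psi(y)|\le e^{2N}\max_{Q_N(y)}|f|+\tfrac12e^{-\gamma'N}\max_{Q_N(y)}|\psi| .\tag{B2}$$

**Lemma 4.** *Assume $(\mathrm P_B)$. Fix $E\in I$ and $K\in\{K_1,\dots,K_L\}$, and put $\rho=K^{n+3}$. Let $\Xi_K$ be the set of $x$ such that*

- *$\beta_N(x+k\alpha,E)\le2$ for all $K\le|k|\le\rho$, and*
- *$\|(\tilde H-E)\psi\|<e^{-K^{n+2}}\|\psi\|$ for some $\psi$ supported in $Q_\rho$.*

*Then $\Xi_K$ is $e^{-K}$-thin.*

*Proof.* Parametrize a coordinate line by $\xi$. Let $A(\xi)$ be the compression of $(\tilde H-E)^2$ to $Q_\rho$. It is entire in $\xi$, with $\|A'\|\le C$ for $|\operatorname{Im}\xi|\le1$.

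Fix $\xi_0\in\Xi_K$. If $\psi$ is supported in $Q_\rho\setminus Q_K$, summing (8) over its support gives

$$\|\psi\|^2\le4(2N+1)^n\big(e^{2N}\langle\psi,A(\xi_0)\psi\rangle+e^{-2\gamma_NN}\|\psi\|^2\big).$$

By the min-max principle, $A(\xi_0)$ has at most $\nu=m(2K+1)^n$ eigenvalues below $e^{-3N}$. Let $\Sigma(\xi)$ be the Schur complement of $A(\xi)$ onto the fixed subspace spanned by their eigenvectors.

On the complex disc $|\xi-\xi_0|\le r_0:=e^{-4N}$, the complementary block has an inverse of norm at most $2e^{3N}$. The off-diagonal blocks are $O(r_0)$. Thus $\Sigma$ is analytic there, and

$$\|\Sigma\|\le1,\qquad\|\Sigma^{-1}\|\le\|A^{-1}\|\le2e^{3N}+4\|\Sigma^{-1}\| .$$

Consequently $|\det\Sigma|\le e^{-K^{n+2}}$ at all points of $\Xi_K$ in the disc.

Next, $B^\sigma=N^2$ and $(2\rho+1)^ne^{-N^2}<r_0/100$. So $(\mathrm P_B)$ provides a real $\xi_1$ within $r_0/100$ of $\xi_0$ at which $\beta_B\le1$ at all sites of $Q_\rho$. Summing (8) at scale $B$ gives $A(\xi_1)\ge e^{-3B}$. Hence $|\det\Sigma(\xi_1)|\ge e^{-3\nu B}$.

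We use Cartan's estimate [23, Lecture 11] in the following form. If $h$ is analytic with $|h|\le1$ on $|\xi-\xi_1|\le6r$, and $|h(\xi_1)|\ge e^{-u}$, then

$$\operatorname{mes}\{\xi\in\mathbb R:|\xi-\xi_1|\le r,\ |h(\xi)|\le e^{-v}\}\le Cre^{-v/u}.$$

Take $h=\det\Sigma$ and $r=r_0/8$. Since $K^{n+2}/(3\nu B)\ge K^{3/2}$, the part of $\Xi_K$ within $r_0/10$ of $\xi_0$ has measure at most $Cr_0e^{-K^{3/2}}$. At most $C/r_0$ such intervals cover $\Xi_K$ on the line. ∎

### 3. Proof of Proposition 2

It suffices to deduce $(\mathrm P_{N^+})$ from $(\mathrm P_N)$ and $(\mathrm P_B)$, since $N$ and $B$ are smaller scales in $\mathcal N$.

Fix $E$. Exclude all $x$ for which $x+y\alpha\in\Xi_{K_j}$ for some $y\in Q_{N^+}$ and some $j\le L$. On each coordinate line, the excluded set has measure at most

$$L(2N^++1)^ne^{-K_1}\le e^{-B}=e^{-(N^+)^\sigma}.$$

We show that $\beta_{N^+}\le1$ for all remaining $x$.

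Choose $K$ as in (B1), and put $M=K^D$ and $\rho=K^{n+3}$. Let $f_*$ and $\psi_*$ be the maxima of $|f|$ and $|\psi|$ on $Q_{M+N}$. By (B2) and Lemma 3, on the shell $\rho-R<|r|\le\rho+R$ we have

$$|\psi(r)|\le2e^{2N}f_*+e^{-\gamma'\rho/2}\max_{Q_K}|\psi|+e^{-\gamma'(M-2\rho)}\psi_* .\tag{B3}$$

Let $\chi=\mathbf 1_{Q_\rho}$. The commutator $[\tilde H,\chi]\psi$ involves only this shell. Since $x\notin\Xi_K$,

$$\|\chi\psi\|\le e^{K^{n+2}}\|(\tilde H-E)\chi\psi\|\le C\rho^ne^{K^{n+2}}\Big(f_*+\max_{\rm shell}|\psi|\Big).$$

Insert (B3). Its middle term is absorbed by the left side, because $\gamma'\rho\ge K^{n+3}/N$ and $K\ge N^2$. With $\gamma''=\gamma'(1-1/N)$, we obtain

$$|\psi(0)|\le e^{2K^{n+2}}\big(f_*+e^{-\gamma'(M-2\rho)}\psi_*\big)\le e^{K_{L+1}}f_*+\tfrac12e^{-\gamma''(M+N)}\psi_* .$$

The last step uses $\gamma'M/N\ge K^{n+4}$.

The same inequality holds about every $y\in Q_{N^+}$, with a radius $M_y+N\le2K_{L+1}$. A second application of Lemma 3, now on $Q_{N^+-R}$, gives

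$$|\psi(0)|\le2e^{K_{L+1}}\|f\|_{Q_{N^+-R}}+e^{-\gamma''(N^+-3K_{L+1})}\|\psi\|_{Q_{N^+}} .$$

The two coefficients are at most $\frac12e^{N^+}$ and $\frac12e^{-\gamma_{N^+}N^+}$. Hence $\beta_{N^+}\le1$. ∎

## Appendix C: Localization and dispersion of the dual network

### 1. Proof of Proposition 3

We eliminate the energy as in [16]. Fix $x$. For $N\in\mathcal N$, consider the pairs $(\alpha,y)$ such that $x+y\in S_N(\alpha,E')$ for some eigenvalue $E'\in I$ of $\hat H_{N^+}(\alpha,x)$. This set has degree at most $N^C$, and its sections are $N^Ce^{-N^\sigma}$-thin.

Apply Lemma 2(b) with degree bound $N^C$, and then the Borel-Cantelli lemma. For almost every admissible $\alpha$, all large $N$, and all such $E'$,

$$\beta_N(x+k\alpha,E')\le2\qquad(\bar K\le|k|<\bar K^D),\tag{C1}$$

where $\bar K$ is a fixed power of $N$. The exceptional sets are jointly measurable in $(\alpha,x)$, so Fubini's theorem gives the order of quantifiers in the proposition.

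Let $\psi\ne0$ be a polynomially bounded solution of $\tilde H\psi=E\psi$ with $E\in I$. Equations (B1) and (B3), with $f=0$, give $\|(\tilde H-E)\chi\psi\|\le e^{-4N}\|\chi\psi\|$ for large $N$. So $\hat H_{N^+}$ has an eigenvalue $E'$ within $e^{-3N}$ of $E$, and $E'\in I$ because $I$ is open. Therefore (C1) holds at $E$ with the bound $3$.

By (B2), Lemma 3, and the polynomial bound on $\psi$,

$$|\psi(r)|\le\bar K^C\big(e^{-\gamma'(|r|-\bar K)}+e^{-\gamma'(\bar K^D-|r|)}\big)\le e^{-\gamma|r|}\qquad(\bar K^2\le|r|\le\bar K^4).$$

Passing to the next scale squares $\bar K$, so these ranges cover all large $r$. By Shnol's theorem, spectrally almost every energy has a nonzero polynomially bounded solution [24]. The spectral measures in $I$ are therefore supported on eigenvalues, with the stated decay. ∎

### 2. Proof of Proposition 4

Parametrize the line by $\xi\in[0,1]$. Suppose that, after shrinking, $\mathcal K$ has positive measure and $E(\mathcal K)$ is null. Constants may now depend on the branch.

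*Step 1: $E$ cannot concentrate on short intervals.* Each $u(\xi)$ has modulus at least $c$ in some cell $y$ with $|y|\le C$. If $z\in I$ and $|E(\xi)-z|\le e^{-3N}$, then for large $N$ the inequality (8) forces $\beta_N>1$ at that cell and at energy $z$. Hence

$$\operatorname{mes}\{\xi\in\mathcal K:|E(\xi)-z|\le e^{-3N}\}\le Ce^{-N^\sigma}\qquad(N\in\mathcal N\text{ large}).\tag{C2}$$

*Step 2: semialgebraic approximation.* By separability of $\ell^2$, we may shrink $\mathcal K$ to a set of positive measure on which $\|u(\xi)-\varphi\|\le1/10$, for one finitely supported unit vector $\varphi$. For each large integer $M$, put $\omega_M=e^{-\gamma M/3}$ and

$$\mathcal L_M(\xi,z)=\omega_M^2\big[(\hat H_M(\xi)-z)^2+\omega_M^2\big]^{-1}.$$

Let $E_M(\xi)$ be the least $z$ with $\langle\varphi,\mathcal L_M(\xi,z)\varphi\rangle\ge3/4$, and set $E_M(\xi)=0$ if there is none. The functions $E_M$ are uniformly bounded and semialgebraic of degree at most $M^C$.

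Two values of $z$ satisfying this inequality differ by at most $2\omega_M$. Otherwise the sum of the two Lorentzians would be below $3/2$ everywhere.

For $\xi\in\mathcal K$, the value $z=E(\xi)$ satisfies the inequality. Indeed, $u_M=\mathbf 1_{Q_M}u$ obeys $\|(\hat H_M-E)u_M\|\le\omega_M^2$. Thus $\|\mathcal L_M^{1/2}u_M\|\to1$ uniformly, and $\|\mathcal L_M^{1/2}\varphi\|\ge9/10-o(1)$. We conclude that

$$|E_M-E|\le2\omega_M\quad\text{on }\mathcal K .\tag{C3}$$

*Step 3: convergence of the derivatives.* Let $p$ be a constant. Cut $[0,1]$ into intervals on which $E_M$ and $E_{M+1}$ are $C^2$, and on which each of the conditions

$$|E_M-E_{M+1}|\le4\omega_M,\qquad|E_M''|\le M^{3p},\qquad|E_{M+1}''|\le M^{3p}$$

either holds throughout or fails throughout. This requires at most $M^{C_1}$ cuts, with $C_1$ independent of $p$. Take $p=C_1+2$. By the Borel-Cantelli lemma, almost every $\xi\in\mathcal K$ is farther than $M^{-p}$ from all cuts for all large $M$.

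On the $M^{-p}$-neighborhood of such a $\xi$, all three conditions hold. The first follows from (C3). Failure of either of the others would produce a second difference of size at least $M^p$, contradicting boundedness.

Taylor's formula with step $\omega_M^{1/2}$ now gives $|E_M'(\xi)-E_{M+1}'(\xi)|\le\omega_M^{1/3}$. So $v(\xi)=\lim E_M'(\xi)$ exists, and

$$|E_M'(\xi)-v(\xi)|\le\omega_M^{1/4}\qquad\text{for large }M.\tag{C4}$$

For $\xi'\in\mathcal K$ at a small distance $h$ from $\xi$, choose $M=\lceil(\ln h)^2\rceil$. Taylor's formula, (C3), and (C4) give

$$E(\xi')-E(\xi)=v(\xi)(\xi'-\xi)+o(h).$$

*Step 4: contradiction.* Suppose that $v\ne0$ on a set of positive measure. A countable decomposition then gives a subset of positive outer measure on which $|E(\xi')-E(\xi)|\ge c|\xi'-\xi|$. Its image cannot be null. Hence $v=0$ almost everywhere on $\mathcal K$.

By (C4), for large $M$ at least half of $\mathcal K$ lies in at most $M^C$ intervals on which $|E_M'|\le\omega_M^{1/4}$. By (C3), $E$ varies by at most $e^{-\gamma M/15}$ on the part of $\mathcal K$ in each such interval. Let $N\in\mathcal N$ be the largest scale with $3N\le\gamma M/15$, so that $N\ge c\sqrt M$. Then (C2) gives

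$$\tfrac12\operatorname{mes}\mathcal K\le M^Ce^{-cM^{\sigma/2}}\longrightarrow0 .$$

This contradiction completes the proof. ∎
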